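\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{assumption}{Assumption}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\p}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\om}{\omega}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\les}{\lesssim}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}

\begin{document}

\title[Gap solitons in the cubic Dirac equations]{Stability and instability of small gap solitons\\ in the cubic nonlinear Dirac equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study small gap solitons of one-dimensional Dirac equations with a potential and a cubic nonlinearity, under perturbations with no prescribed spatial decay. For the Thirring nonlinearity we prove orbital and local asymptotic stability in the charge space $L^2$, and also in $H^s$ for $\frac12<s\le1$. When self-phase modulation is present, as in the Bragg grating equations, we prove that every gap soliton is orbitally unstable in $H^s$ for $0<s<1$, a range which includes the energy space. The stability proof uses a Miura transformation that replaces the sign-indefinite Dirac energy by a positive Klein--Gordon energy.
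\end{abstract}

\maketitle

\section{Introduction}

Small solitary waves of the one-dimensional Schr\"odinger equation with a trapping potential are by now well understood. Mizumachi \cite{Miz} proved their asymptotic stability in $H^1$ for quintic and higher powers. The cubic power was reached by Chen \cite{Chen} for data in a weighted space, and by Cuccagna and Maeda \cite{CM1,CM2} for data in $H^1$. The unweighted cubic results depend on two positivity properties: the energy controls the $H^1$ norm, and the momentum flux gives a virial inequality.

The Dirac equation has neither property. Asymptotic stability has therefore been obtained from dispersive estimates, in three dimensions \cite{Bou,BC} and, for quintic and higher powers, in one dimension \cite{PS,CPSt}. In particular, Pelinovsky and Stefanov \cite{PS} proved that the small gap solitons trapped by a potential are asymptotically stable in $H^1$ for such powers. The physical models, however, are cubic. The authors of \cite{PS} also record the common belief that the indefinite energy should make gap solitons nonlinearly unstable. The cubic stability results known to us concern the integrable massive Thirring model without a potential. Its solitons are orbitally stable in $L^2$ \cite{CPS} and, for a range of frequencies, in $H^1$ \cite{PSh}. They are asymptotically stable for generic data in weighted spaces \cite{HLQ}. These proofs use conservation laws or scattering data that a potential destroys.

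We consider the setting of \cite{PS} with cubic terms and without weights on the data. We show that the answer depends on the nonlinearity.
\begin{itemize}
\item For the Thirring nonlinearity, every solution of small charge converges locally to a single gap soliton, and the small gap solitons are orbitally stable in $L^2$ (Theorem \ref{thm1}). Neither regularity nor decay is required of the data. Stability also holds in $H^s$ for $\frac12<s\le 1$ (Theorem \ref{thm2}), so that the space $H^1$ of \cite{PS} is covered.
\item If self-phase modulation is present, every gap soliton is orbitally unstable in $H^s$ for $0<s<1$, whatever its spectral stability (Theorem \ref{thm3}). This confirms the belief mentioned above for the Bragg grating equations in the energy space $H^{1/2}$.
\end{itemize}
Thus, for nonlinearities depending only on the moduli of the two components and for $\frac12<s<1$, small gap solitons are stable in $H^s$ exactly in the Thirring case. We do not treat the Gross--Neveu nonlinearity, and we do not decide the stability of the Bragg solitons in $H^1$.

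In the absence of weights the radiation need not disperse, since the Thirring model has solitons of arbitrarily small $H^1$ norm. What must be shown is that the radiation does not keep returning to the gap soliton. To this end we apply a Miura transformation to the remainder alone. The new unknown satisfies a Klein--Gordon type equation with an exponentially localized source. Its momentum is conserved by the cubic terms exactly, and the corresponding flux has the same sign on both branches of the continuous spectrum. This restores a virial inequality at the level of $L^2$.

Several ingredients come from earlier work. The Miura transformation is the Riccati form of the Lax pair of the Thirring model \cite{KM}, and the relation of that model to the complex sine-Gordon equation is classical, see \cite{BG}. Miura maps were used for $L^2$ stability by Merle and Vega \cite{MV}, and conservation laws with a spectral parameter for low regularity bounds in \cite{KV,KVZ}. The treatment of the quartic terms in the virial identity follows Kowalczyk, Martel and Mu\~noz \cite{KMM}. The combination of a virial inequality at a large scale with Kato smoothing is due to Cuccagna, Maeda and Scrobogna \cite{CM2,CMS}. The estimates along characteristics are in the spirit of Candy \cite{Candy}. The instability proof adapts the small dispersion argument of Christ, Colliander and Tao \cite{CCT} to long times.

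Sections 2 and 3 describe the equations and their small gap solitons. Section 4 sets up the modulation equations and states the main results. Section 5 contains the linear estimate, Section 6 the estimates along characteristics, and Section 7 the Miura transformation and the virial inequality. The three theorems are proved in Sections 8, 9 and 10.

We use the following notations. The norm of $L^2(\R)$ is $\|\cdot\|$, and $\langle f,g\rangle=\int\bar f\cdot g\,dx$. The norm of $L^2([0,T]\times\R)$ is $\|\cdot\|_T$. We write $\langle x\rangle=(1+x^2)^{1/2}$ and $\p_\pm=\p_t\pm\p_x$, and $\sigma_1,\sigma_3$ are the Pauli matrices. Constants implied by $\les$ and $O(\cdot)$ depend only on the equation and on Sobolev exponents. They never depend on $T$ or on the parameters $A$ and $h$ introduced below.

\section{The nonlinear Dirac equations}

For $\psi=(\psi_1,\psi_2)$ we consider
\begin{equation}\label{nld}
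i\psi_t=H\psi+N(\psi),\qquad H=H_0+V(x),\qquad H_0=-i\sigma_3\p_x-\sigma_1,
\end{equation}
where $V$ is a bounded Hermitian matrix and
$$
N=\nabla_{\bar\psi}W,\qquad W=c_1(|\psi_1|^4+|\psi_2|^4)+c_2|\psi_1|^2|\psi_2|^2 .
$$
The real coefficients $c_1$ and $c_2$ measure self-phase and cross-phase modulation. The Bragg grating equations \cite{GWH} have $c_2=4c_1$. The Thirring nonlinearity has $c_1=0$ and $c_2\ne0$. In the latter case we take $c_2=-1$. This is achieved by scaling and, if necessary, by the substitution $\psi\mapsto\sigma_3\bar\psi$, which replaces $H$ by $-\sigma_3\bar H\sigma_3$ and preserves our assumptions.

Solutions satisfy $\p_t|\psi|^2+\p_x(|\psi_1|^2-|\psi_2|^2)=0$. Hence the charge $\|\psi\|^2$ is conserved, the speed of propagation is at most one, and for every $x$
\begin{equation}\label{flux}
\int|\psi_2(t,x+t)|^2dt\le\tfrac12\|\psi(0)\|^2,\qquad \int|\psi_1(t,x-t)|^2dt\le\tfrac12\|\psi(0)\|^2 .
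\end{equation}

\begin{proposition}\label{wp}
Equation \eqref{nld} is globally well-posed in $H^s$ for $\frac12<s\le1$. If $c_1=0$, the solution map extends uniquely to a Lipschitz map from a small ball of $L^2$ into $C([0,T];L^2)$, for every $T$.
\end{proposition}

\begin{proof}
The group $e^{-itH}$ is bounded on $H^s$ for $0\le s\le1$, and for $s>\frac12$ we have $\|N(\psi)\|_{H^s}\les\|\psi\|^2_{L^\infty}\|\psi\|_{H^s}$. The cubic terms only change phases, so $|\p_+|\psi_1||\les|\psi_2|$ and $|\p_-|\psi_2||\les|\psi_1|$. This bounds $\|\psi\|_{L^\infty}$ on bounded time intervals and gives the first claim, as in \cite{GWH}.

For the second claim we argue as in \cite{Candy}. On $[0,\tau]$ let
$$\|\psi\|_*=\big\|\sup_t|\psi_1(t,\cdot+t)|\big\|+\big\|\sup_t|\psi_2(t,\cdot-t)|\big\| .$$
The integrals in \eqref{flux}, taken over $[0,\tau]$, are bounded by $\|\psi\|_*^2$ for any function $\psi$. Integration along characteristics shows that $H^1$ solutions satisfy $\|\psi\|_*\les\|\psi(0)\|+\tau\|\psi\|_*$ and
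$$
\|\psi-\psi'\|_*\les\|\psi(0)-\psi'(0)\|+(\tau+\|\psi\|_*^2+\|\psi'\|_*^2)\|\psi-\psi'\|_* .
$$
We take $\tau$ small and iterate, using conservation of charge.
\end{proof}

By an $L^2$ solution we mean one given by this extension.

\section{Stationary small gap solitons}

Our hypothesis on $H$ is that of \cite{PS}, with a general Hermitian potential.

\begin{assumption}\label{ass}
$|V(x)|\le Ce^{-\ka_0|x|}$ for some $\ka_0>0$. The operator $H$ has exactly one eigenvalue $\om_0$ in $(-1,1)$, with normalized eigenfunction $\phi_0$. The equations $Hf=\pm f$ have no nonzero bounded solutions.
\end{assumption}

We fix a small $\ka\in(0,\frac14]$ with $3\ka\le\ka_0$, and put
$$\rho(x)=e^{-\ka|x|}.$$

\begin{proposition}\label{bs}
For small $z\in\C$ there are $Q[z]\in H^1$ and $\om(z)\in\R$, smooth in $z$, such that
$$
HQ+N(Q)=\om Q,\qquad Q[z]=z\big(\phi_0+q(|z|^2)\big),\qquad q(0)=0,\quad\om(0)=\om_0,
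$$
and $\om$ depends only on $|z|$. The functions $\phi_0$ and $q(|z|^2)/|z|^2$, the derivatives of $Q$ in $z$ of order one and two, and the $x$-derivatives of all these functions are $O(\rho^3)$.
\end{proposition}

\begin{proof}
We solve $(H-\om)(\phi_0+q)+|z|^2N(\phi_0+q)=0$ for $q\perp\phi_0$ and $\om\in\C$. The linearization $(q,\om)\mapsto(H-\om_0)q-\om\phi_0$ is invertible. It remains so in spaces with the weight $e^{3\ka\langle x\rangle}$ if $\ka$ is small, because conjugation by this weight changes $H$ by $O(\ka)$. The implicit function theorem applies. Pairing the equation with $Q$ shows that $\om$ is real. The bounds on $x$-derivatives follow from the equation.
\end{proof}

The small gap solitons are the solutions $e^{-i\om(z)t}Q[z]$.

\section{Modulation equations and main results}

We use the standard decomposition, see \cite{GNT}. Write $z=z_1+iz_2$, $Q_j=\p Q/\p z_j$ and $Q'w=Q_1\Re w+Q_2\Im w$. By the implicit function theorem, every $\psi$ with $\ve=\|\psi\|$ small has a unique representation, with $z$ small,
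\begin{equation}\label{dec}
\psi=Q[z]+\eta,\qquad \Re\langle iQ_j[z],\eta\rangle=0,\quad j=1,2 .
\end{equation}
The parameter $z$ depends smoothly on $\psi\in L^2$. Gauge covariance gives $Q'(iz)=iQ$, so $\Re\langle Q,\eta\rangle=0$. Consequently
\begin{equation}\label{pyth}
\|\psi\|^2=\|Q[z]\|^2+\|\eta\|^2,\qquad |z|\les\ve,\qquad|\langle\phi_0,\eta\rangle|\les\ve^2\|\rho\eta\| .
\end{equation}

For an $H^1$ solution put $\mu=\dot z+i\om(z)z$. Then
\begin{equation}\label{eta}
i\eta_t=H_0\eta+N(\eta)+F,\qquad F=V\eta+F_1+F_2,
\end{equation}
where $F_1=N(Q+\eta)-N(Q)-N(\eta)$ and $F_2=-iQ'\mu$.

The operator $L=H+N'(Q)$ is symmetric for $\Re\langle\cdot,\cdot\rangle$, and $(L-\om)Q_j=(\p_{z_j}\om)Q$. Differentiating $Q'(iz)=iQ$ gives $Q_j'(iz)+Q'(i\,\p_{z_j}z)=iQ_j$. By these two identities, the terms linear in $\eta$ cancel when \eqref{dec} is differentiated in $t$, and
$$
\Re\langle Q_j,iQ'\mu\rangle+\Re\langle iQ_j'\mu,\eta\rangle=\Re\langle Q_j,N(Q+\eta)-N(Q)-N'(Q)\eta\rangle .
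$$
As a linear function of $\mu$, the left side is a small perturbation of an invertible map. Hence
\begin{equation}\label{mod}
|\mu|\les\int\rho^3\big(\ve|\eta|^2+|N(\eta)|\big)dx .
\end{equation}

We can now state the results.

\begin{theorem}\label{thm1}
Let Assumption \ref{ass} hold, and let $c_1=0$, $c_2\neq0$. There are $\ve_0,C>0$ such that every $L^2$ solution with $\|\psi(0)\|\le\ve_0$, decomposed as in \eqref{dec}, satisfies
\begin{equation}\label{main}
\sup_{t\ge0}\|\eta(t)\|^2+\sum_{j=0}^\infty\ \sup_{j\le t\le j+1}\|\rho\,\eta(t)\|^2\le C\|\eta(0)\|^2 .
\end{equation}
With $\theta(t)=\int_0^t\om(z(s))ds$, the function $e^{i\theta(t)}z(t)$ has total variation at most $C\|\eta(0)\|^2$ on $[0,\infty)$. If $z_+$ is its limit, then
$$
\psi(t)-e^{-i\theta(t)}Q[z_+]\to0\quad\text{in }L^2_{\rm loc}\quad\text{as }t\to\infty .
$$
Moreover, for $|z_*|\le\ve_0$,
\begin{equation}\label{orb}
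\sup_{t\ge0}\ \inf_{\varphi\in\R}\|\psi(t)-e^{i\varphi}Q[z_*]\|\le C\|\psi(0)-Q[z_*]\| .
\end{equation}
\end{theorem}

\begin{theorem}\label{thm2}
Assume in addition that $V$ is Lipschitz with $|V'(x)|\le Ce^{-\ka_0|x|}$, and let $\frac12<s\le1$. If $\|\psi(0)\|_{H^s}$ is small enough, then
$$\sup_{t\ge0}\|\eta(t)\|_{H^s}\les\|\eta(0)\|_{H^s},\qquad\lim_{t\to\infty}\|\rho\,\eta(t)\|_{L^\infty}=0,$$
and \eqref{orb} holds with $H^s$ norms on both sides.
\end{theorem}

\begin{theorem}\label{thm3}
Let $c_1\ne0$, let $V$ be any bounded Hermitian potential, and let $0<s<1$. Every ball of $H^s$ contains, for every $M$, a datum $\psi(0)\in C_c^\infty$ such that $\sup_{t\ge0}\|\psi(t)\|_{H^s}>M$. In particular, every gap soliton is orbitally unstable in $H^s$. If $s>\frac12$, then $\sup_{t\ge0}\|\psi(t)\|_{H^s}=\infty$ for a dense $G_\de$ set of data in $H^s$.
\end{theorem}

\begin{corollary}
Let $V$ be as in Theorem \ref{thm2}, let $W\not\equiv0$ and $\frac12<s<1$. The small gap solitons are orbitally stable in $H^s$ if and only if $c_1=0$.
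\end{corollary}

\section{A linear estimate for the operator $H$}

Let $P_cf=f-\langle\phi_0,f\rangle\phi_0$. We need a variant of the Mizumachi estimates of \cite{Miz,PS} in which the source carries no weight.

\begin{lemma}\label{lin}
If $i\xi_t=H\xi+S$ on $[0,T]$, then $\|\rho P_c\xi\|_T\les\|\xi(0)\|+\|S\|_{L^1_xL^2_t}$.
\end{lemma}

\begin{proof}
We claim that the kernel of $(H-\la)^{-1}P_c$ is $O(\min(\langle x\rangle,\langle x'\rangle))$, uniformly for $\Im\la\ne0$. Given the claim, the homogeneous estimate is Kato's smoothing theorem \cite{Kato}. The Duhamel term is bounded in $L^2_t$ by $C\langle x\rangle\|S\|_{L^1_xL^2_t}$ for each $x$, by the Plancherel theorem in $t$ and the Minkowski inequality in $x'$. The lemma follows.

By self-adjointness it suffices to consider $\Im\la>0$. For $\Im\la\ge0$ let $k=\sqrt{\la^2-1}$, with $\Im k\ge0$ and $k\sim\la$ at infinity. The equation $Hf=\la f$ reads $f'=(B-i\sigma_3V)f$ with $B=i\sigma_3(\la+\sigma_1)$. Since $B^2=-k^2$, we have $|e^{xB}|\les\langle x\rangle e^{|x|\Im k}$. The Volterra equations give solutions $f^\pm$, continuous in $\la$, with
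$$
e^{-ikx}f^+\to(1,k-\la)\ \ (x\to+\infty),\qquad e^{ikx}f^-\to(k-\la,1)\ \ (x\to-\infty).
$$
They satisfy $|f^\pm|\les\langle\max(\mp x,0)\rangle e^{\mp x\Im k}$ uniformly in $\la$. The trace of $i\sigma_3V$ is imaginary, so $\mathcal W(\la)=|\det(f^+,f^-)|$ does not depend on $x$. The resolvent kernel is bounded by
$$
C\,\mathcal W^{-1}|f^+(\max(x,x'))|\,|f^-(\min(x,x'))|\les\mathcal W^{-1}\min(\langle x\rangle,\langle x'\rangle).
$$

It remains to bound $\mathcal W$ from below. If $\Im k>0$, a zero of $\mathcal W$ is an eigenvalue. At $\la=\pm1$ a zero would give a bounded solution. For real $|\la|>1$ the constant $|f_1|^2-|f_2|^2$ is positive for $f^+$ and negative for $f^-$, so $\mathcal W\ne0$. As $|\la|\to\infty$, the Riemann--Lebesgue lemma in the Volterra equations shows that $e^{-ikx}f^+\to(e^{i\int_x^\infty V_{11}},0)$. The analogous limit holds for $f^-$, and $\mathcal W\to1$. This proves the claim outside a small disk around $\om_0$. Inside the disk the kernel of $(H-\la)^{-1}P_c$ is analytic in $\la$, and the maximum principle applies.
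\end{proof}

\section{Estimates along characteristics}

In Sections 6--9 we take $c_1=0$, $c_2=-1$. We work on $[0,T]$ with an $H^1$ solution of small charge, and put
$$
\ve=\|\psi(0)\|,\qquad\de=\|\eta(0)\|,\qquad K=\sup_{[0,T]}\|\eta(t)\|\le\ve,\qquad y(t)=\|\rho\eta(t)\| .
$$
Write $\eta=(u,v)$ and $-iF=(f,g)$, and introduce the covariant derivatives
$$
D_+=\p_+-i|v|^2,\qquad D_-=\p_--i|u|^2,\qquad D_t=\tfrac12(D_++D_-),\qquad D_x=\tfrac12(D_+-D_-).
$$
Equation \eqref{eta} becomes
\begin{equation}\label{uv}
D_+u=iv+f,\qquad D_-v=iu+g .
\end{equation}

We extend functions by zero for $t\notin[0,T]$ and set
$$
I_\pm G(t,x)=\int_0^1|G(t-s,x\mp s)|\,ds,\qquad S_\pm G(t,x)=\sup_{0\le s\le1}|G(t-s,x\mp s)| .
$$
For a weight $w>0$ with $|w'|\le w$ and a vector $G=(G_1,G_2)$ let
$$
\|G\|_{I,w}=\|w(I_+G_1+I_-G_2)\|_{L^2(\R^2)},\qquad\|G\|_{S,w}=\|w(S_+G_1+S_-G_2)\|_{L^2(\R^2)} .
$$
Since $\iint I_\pm G=\iint|G|$, we have $\|G\|_{I,w}\les\|wG\|_T\les\|G\|_{S,w}$ and
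\begin{equation}\label{dual}
\iint w w'\,(|G_1G_1'|+|G_2G_2'|)\,dx\,dt\les\|G\|_{S,w}\|G'\|_{I,w'}
\end{equation}
for any two such weights $w,w'$ and vectors $G,G'$. From \eqref{flux} and $|Q|\les\ve$ we obtain the transversality bound
\begin{equation}\label{trans}
I_+(|v|^2)+I_-(|u|^2)\les\ve^2 .
\end{equation}

The quantity to be estimated is
$$Y=\|\eta\|_{S,\rho}.$$
It is finite and continuous in $T$, by dominated convergence, and $Y\les\de$ for $T=0$. In Sections 6--8 we make the bootstrap assumption $Y\le1$. We also define
$$
P=\tfrac12\Re(\bar vg-\bar uf),\qquad\sigma(t)=\int\langle x\rangle\rho^{-1}|F|\,dx,\qquad\pi(t)=\int\rho^{-1}|P|\,dx,
$$
and $y^*(t)=\sup_{[t-1,t]}y$, $\sigma^*(t)=\int_{t-1}^t\sigma$.

\begin{lemma}\label{char}
The following estimates hold, where $w\le1$ is any weight as above:
\begin{gather}
\|\mu\|_{L^1}\les\ve Y^2,\qquad K\les\de+\ve Y,\label{c1}\\
\|F_1+F_2\|_{I,\rho^{-2}}\les\ve Y,\qquad\|F\|_{I,\rho^{-2}}\les Y,\qquad\|N(\eta)\|_{I,w}\les\ve^2\|\eta\|_{S,w},\label{c2}\\
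Y\les\de+\|\rho\eta\|_T,\qquad\|\eta\|_{S,w}\les\de+\|w\eta\|_T+Y,\label{c3}\\
\|y^*\|_{L^2}+\|\sigma^*\|_{L^2}\les Y,\qquad\int_0^T(y\sigma+\pi)\,dt\les Y^2 .\label{c4}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{trans},
$$I_+(|v|^2u)\le S_+u\cdot I_+(|v|^2)\les\min\big\{\ve^2S_+u,\ \ve\,S_+u\,(I_+|v|^2)^{1/2}\big\},$$
and similarly for $I_-(|u|^2v)$. This gives the last bound in \eqref{c2}. With \eqref{mod} it gives the first bound in \eqref{c1}. Since $|\frac d{dt}\|Q[z]\|^2|\les\ve|\mu|$, the second bound in \eqref{c1} follows from \eqref{pyth}.

The first component of $F_1$ is $O(|Q|^2|\eta|+|Q||v||\eta|)$. By \eqref{trans} its image under $I_+$ is $O(\ve^2\rho^3(I_+|\eta|^2)^{1/2})$. The second component is symmetric. Also $\|F_2\|_{I,\rho^{-2}}\les\|\mu\|_{L^1}$ and $\|V\eta\|_{I,\rho^{-2}}\les\|\rho\eta\|_T$. This proves \eqref{c2}.

By \eqref{uv}, $|\p_+|u||\le|v|+|f|$. With $G=|u|+|v|+|f|$ it follows that
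$$
S_+u(t,x)\le\mathbf 1_{[0,2]}(t)\,|u(0,x-t)|+I_+G(t,x)+I_+G(t-1,x-1),
$$
and likewise for $v$. Hence $\|\eta\|_{S,w}\les\de+\|w\eta\|_T+\|F\|_{I,w}$. This gives \eqref{c3}, after the term $\ve Y$ is absorbed in the case $w=\rho$.

Finally, $y^*(t)\les\|\rho(S_+u+S_-v)(t)\|$ and $\sigma^*(t)\les\|\rho^{-2}(I_+f+I_-g)(t)\|$. We have $\int y\sigma\le\int y^*\sigma^*$, and $\int\pi$ is estimated by \eqref{dual}.
\end{proof}

\section{The Miura transformation and the virial inequality}

\subsection{The Riccati equations}
Let $0<h\le1$. Suppose that at each time $\nu$ solves
\begin{equation}\label{ric}
2hD_x\nu=\nu-v-ih\bar v\nu^2-ihu+h^2(\nu+\bar u\nu^2).
\end{equation}
Then a single function $e$ measures the defect in both equations
\begin{equation}\label{ric2}
hD_+\nu=\nu-v-ih\bar v\nu^2+he,\qquad D_-\nu=iu-h(\nu+\bar u\nu^2)+e .
\end{equation}

\begin{lemma}\label{defect}
The defect satisfies
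$$
2hD_xe=(1+h^2-2ih\bar v\nu+2h^2\bar u\nu)\,e-g-ihf-ih\bar g\nu^2+h^2\bar f\nu^2+4ihP\nu .
$$
\end{lemma}

\begin{proof}
By \eqref{uv}, $[D_-,D_+]=-i(\p_-|v|^2-\p_+|u|^2)=4i\Im(\bar vu)-4iP$. Apply $D_-$ to the first equation in \eqref{ric2}, apply $hD_+$ to the second, and subtract. Let $Z=-h\nu-2h\bar u\nu^2+2ih^2\bar v\nu^2+2ih^2\bar u\bar v\nu^3$. The terms free of $e,f,g$ are $Z+2h\bar vu\nu$ in the first equation and $Z+2h\bar uv\nu$ in the second. Their difference $4ih\Im(\bar vu)\nu$ cancels the first term of the commutator. The remaining terms give the stated equation.
\end{proof}

In the rest of this section $h=1$. Put
$$
r=i\nu,\qquad\al=\tfrac12(u-iv),\qquad\be=-\tfrac12(u+iv),\qquad\gamma=\al+r .
$$
Then \eqref{uv} and \eqref{ric2} become
\begin{equation}\label{ab}
\begin{aligned}
D_t\al&=D_x\be-\be+f_1,&\qquad D_xr&=\gamma+i\bar\be r^2,\\
D_t\be&=D_x\al+\al+f_2,&D_tr&=\be+i\bar\al r^2+ie,
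\end{aligned}
\end{equation}
with $f_1=\frac12(f-ig)$ and $f_2=-\frac12(f+ig)$. At the linear level, and without sources, $\al=r_x-r$, $\be=r_t$ and $r_{tt}=r_{xx}-r$. The Klein--Gordon energy of $r$ is then a multiple of the charge of $\eta$.

We define $r$ as the small solution in $C_0(\R)$ of
$$
r(x)=-\int_x^\infty\exp\Big(x-x'-\frac i2\int_x^{x'}(|v|^2-|u|^2)\Big)(\al+i\bar\be r^2)(x')\,dx' .
$$
It exists by the contraction principle and depends smoothly on $\eta$ in a small ball of $L^2$. So $r$ is $C^1$ in $t$ with values in $C_0(\R)$, and $e$ is bounded in $x$. With $\Gamma G(x)=\int_x^\infty e^{x-x'}|G(x')|dx'$ we have
\begin{equation}\label{rb}
|r|\le\Gamma\eta\les\rho^{-1}y,\qquad\|r\|+\|r\|_{L^\infty}\les\|\eta\|,\qquad|e|\les\Gamma(|F|+|P|).
\end{equation}
The last bound follows by integrating the equation of Lemma \ref{defect} from $+\infty$, since $\int|\eta||r|\les1$.

\subsection{Two identities}
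Direct differentiation, using \eqref{ab}, gives
\begin{align}
\p_t\Re(\bar\be r)-\p_x\Re(\bar\al r)&=|\be|^2-|\al|^2+E,\qquad E=\Re(\bar f_2r+i\bar\be e),\label{id1}\\
\p_t\Re(\bar\be\al)-\tfrac12\p_x(|\al|^2+|\be|^2)&=|\al|^2-|\be|^2+P.\notag
\end{align}
In \eqref{id1} the two quartic terms $\Re(i\bar\al\bar\be r^2)$ cancel. The sum of these identities is the momentum law
\begin{equation}\label{id2}
\p_t\Re(\bar\be\gamma)-\p_x\big[\tfrac12(|\al|^2+|\be|^2)+\Re(\bar\al r)\big]=P+E .
\end{equation}
Its right side is localized. Indeed, \eqref{rb} and the Fubini theorem give $\int\langle x\rangle(|P|+|E|)dx\les y\sigma+\pi$. By \eqref{c4},
\begin{equation}\label{err}
\int_0^T\!\!\int\langle x\rangle(|P|+|E|)\,dx\,dt\les Y^2 .
\end{equation}

\subsection{The virial inequality}
Fix a smooth even convex function $\vartheta$ with $\vartheta(x)=|x|$ for $|x|\ge1$. For $A\ge4/\ka$ put
$$
\zeta=e^{-\vartheta/A},\qquad\Phi(x)=\int_0^x\zeta^2,\qquad X=\|D_x(\zeta r)\|_T .
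$$

\begin{proposition}\label{vir}
If $\ve A$ is sufficiently small, then
$$
X\les A^{1/2}K+Y,\qquad\|\zeta^2r\|_T\les A(X+Y),\qquad\|\zeta^2\eta\|_T\les A^{3/2}(K+Y).
$$
\end{proposition}

\begin{proof}
Let $\mathcal I=\int\Phi\Re(\bar\be\gamma)+\frac12\Phi'\Re(\bar\be r)\,dx$, so that $|\mathcal I|\les AK^2$. In the next two formulas for $\dot{\mathcal I}$ we omit the terms containing $P$ and $E$. They are controlled by \eqref{err} uniformly in $A$, because $|\Phi|\le|x|$. By \eqref{id1} and \eqref{id2},
$$
-\dot{\mathcal I}=\int\Phi'\big(|\al|^2+\Re(\bar\al r)\big)+\tfrac12\Phi''\Re(\bar\al r)\,dx .
$$
The equation for $D_xr$ gives $\Re(\bar\al r)=\frac12\p_x|r|^2-|r|^2+|r|^2\Im(\bar\be r)$. Since $|\al|^2+\Re(\bar\al r)=|\gamma|^2-|r|^2-\Re(\bar\al r)$, we obtain
$$
-\dot{\mathcal I}=\int\Phi'|\gamma|^2-\tfrac14\Phi'''|r|^2-(\Phi'-\tfrac12\Phi'')|r|^2\Im(\bar\be r)\,dx .
$$
Integration by parts shows that
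$$
\int\Phi'|D_xr|^2-\tfrac14\Phi'''|r|^2\,dx=\|D_x(\zeta r)\|^2-\frac1{2A}\int\vartheta''\zeta^2|r|^2dx .
$$
The last term is $O(y^2)$. Let $\mathfrak x(t)=\|D_x(\zeta r)\|$. We use $\gamma=D_xr-i\bar\be r^2$ and $\zeta|D_xr|\le|D_x(\zeta r)|+\zeta|r|/A$. The remaining terms in $\dot{\mathcal I}$ are then bounded by a constant times
\begin{equation}\label{quart}
\int\zeta^2|\be||r|^3+\int\zeta^2|\be|^2|r|^4+\mathfrak x\,\Big(\int\zeta^2|\be|^2|r|^4\Big)^{1/2}.
\end{equation}

The interval $|x|\le1$ contributes $O(\ve^2(\mathfrak x^2+y^2))$ to \eqref{quart}. Consider $x\ge1$; the case $x\le-1$ is the same. The function $m=\zeta|r|$ satisfies $\|m'\|\le\mathfrak x$. Put
$$J_n=\int_1^\infty\zeta^2|r|^n=\int_1^\infty e^{(n-2)x/A}m^n.$$
We integrate by parts and discard the negative boundary term at $x=1$:
$$
J_4\le2A\|r\|_{L^\infty}J_4^{1/2}\mathfrak x,\qquad J_3\le3AJ_4^{1/2}\mathfrak x .
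$$
Thus $J_3\les A^2\ve\,\mathfrak x^2$. The function $\varpi=\zeta|r|^{3/2}$ has $\varpi'=\varpi/(2A)+\frac32|r|^{1/2}m'$. Hence $\|\varpi\|_{H^1(1,\infty)}^2\les A^2\ve\,\mathfrak x^2$, and
$$
\int_1^\infty\zeta^2|\be||r|^3\le\|\be\|\,\|\varpi\|_{L^4}^2\les A^2\ve^2\mathfrak x^2,\qquad\int_1^\infty\zeta^2|\be|^2|r|^4\les\ve^3\|\varpi\|^2_{L^\infty}\les A^2\ve^4\mathfrak x^2 .
$$
So \eqref{quart} is $O(A^2\ve^2\mathfrak x^2+y^2)$. Integration in time gives $X^2\les AK^2+Y^2$.

Next, $m(x)\le m(0)+|x|^{1/2}\mathfrak x$ and $m(0)\les y$. Multiplying by $\zeta$ and integrating gives the bound for $\zeta^2r$. From $\al=D_xr-r-i\bar\be r^2$ we get
$$\|\zeta^2\al\|_T\les X+\|\zeta^2r\|_T+\ve^2\|\zeta^2\be\|_T.$$
Integrating \eqref{id1} against $\zeta^4$ gives
$$\|\zeta^2\be\|_T\les\|\zeta^2\al\|_T+\|\zeta^2r\|_T+K+Y.$$
These two inequalities imply the last bound.
\end{proof}

\section{Proof of Theorem \ref{thm1}}

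We localize $\eta$ to the region $|x|\le2A$ and apply Lemma \ref{lin}. A plain cutoff would produce a commutator containing $\eta$ itself, which is too large. We therefore apply the cutoff to the Miura variable. Fix a smooth function equal to one on $[-1,1]$ and supported in $[-2,2]$, let $\chi$ be its dilate by the factor $A$, and put
$$
\tilde\eta=(\tilde u,\tilde v)=(\chi u+\chi'r,\ \chi v+i\chi'r).
$$
By \eqref{ric2}, $D_+r=r-iv-\bar vr^2+ie$ and $D_-r=-r-u+i\bar ur^2+ie$. Together with \eqref{uv} this yields
\begin{align*}
\p_+\tilde u-i\tilde v&=\chi(i|v|^2u+f)+\chi''r+\chi'(2\gamma+i|v|^2r-\bar vr^2+ie),\\
\p_-\tilde v-i\tilde u&=\chi(i|u|^2v+g)-i\chi''r-\chi'(2i\gamma+|u|^2r+\bar ur^2+e).
\end{align*}
We substitute $\gamma=D_xr-i\bar\be r^2$ and write this system as
$$i\tilde\eta_t=H\tilde\eta+S+R.$$
Here $S$ consists of the terms $\chi''r$ and $\chi'D_xr$, and $R$ contains the rest. Both are supported in $|x|\le2A$, where $\zeta\ge e^{-2}$. Proposition \ref{vir} gives
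\begin{equation}\label{S}
\|S\|_{L^1_xL^2_t}\les A^{1/2}\big(A^{-1}X+A^{-2}\|\zeta^2r\|_T\big)\les A^{-1/2}(X+Y)\les K+A^{-1/2}Y .
\end{equation}

There are four kinds of terms in $R$, which we estimate in the norm $\|\cdot\|_{I,1}$.
\begin{itemize}
\item The term $\chi(N(\eta)+F_1+F_2)$ is $O(\ve^2\|\eta\|_{S,\zeta^2}+\ve Y)$ by \eqref{c2}.
\item The cubic terms with the factor $\chi'$ are $O(\ve^2\|\zeta^2\eta\|_T)$. Here we use $|r|\les\ve$ and \eqref{trans}, noting that $|v|^2r$ occurs only in the first component and $|u|^2r$ only in the second.
\item The term $V(\chi\eta-\tilde\eta)$ is $O(e^{-\ka A}\|\zeta^2r\|_T)$.
\item By \eqref{rb}, $|e|\les\rho(\sigma+\pi)$. So $\chi'e$ is $O(e^{-\ka A}(Y+Y^2))$ by \eqref{c4}.
\end{itemize}
Put $b=\ve+e^{-\ka A/2}$. By \eqref{c3} and Proposition \ref{vir},
\begin{equation}\label{R}
\|R\|_{I,1}\les bA^{3/2}(K+Y).
\end{equation}

Let $G$ solve $(\p_t+\sigma_3\p_x+1)G=-iR$ with $G(0)=0$. Then
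$$|G_1(t,x)|\le\sum_{n\ge0}e^{-n}I_+R_1(t-n,x-n),$$
and similarly for $G_2$. Each term of the sum is supported in an $x$-interval of length $O(A)$. Hence $\|G\|_T+\|G\|_{L^1_xL^2_t}\les A^{1/2}\|R\|_{I,1}$. The difference $\xi=\tilde\eta-G$ satisfies
$$
i\xi_t=H\xi+S-(\sigma_1-V-i)G,\qquad\|\xi(0)\|\les\de .
$$
Lemma \ref{lin}, \eqref{S} and \eqref{R} give
$$
\|\rho P_c\xi\|_T\les\de+K+A^{-1/2}Y+bA^2(K+Y).
$$

The function $\eta-\tilde\eta$ vanishes for $|x|\le A$, so
$$\|\rho(\eta-\tilde\eta)\|_T\les e^{-\ka A/2}(\|\zeta^2\eta\|_T+\|\zeta^2r\|_T)\les bA^{3/2}(K+Y).$$
By \eqref{pyth}, $\|\langle\phi_0,\xi\rangle\|_{L^2_t}\les\ve^2Y+\|\rho(\eta-\tilde\eta)\|_T+\|G\|_T$. We combine these bounds with \eqref{c3}, and then use $K\les\de+\ve Y$:
$$
Y\les\de+K+(A^{-1/2}+bA^2)(K+Y)\les(1+bA^2)\de+(A^{-1/2}+bA^2)Y .
$$
The constant does not depend on $A$, $\ve$ or $T$. We choose $A$ large and then $\ve_0$ small. This gives $Y\les\de$, which closes the bootstrap. Thus, for all $T$,
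\begin{equation}\label{final}
K+Y+\|y^*\|_{L^2}\les\de,\qquad\|\mu\|_{L^1}\les\ve\de^2 .
\end{equation}

For $H^1$ solutions this proves \eqref{main}. It also proves the bound on the total variation, since $\frac d{dt}(e^{i\theta}z)=e^{i\theta}\mu$. Both bounds pass to $L^2$ solutions by Proposition \ref{wp} and lower semicontinuity. They imply that $\|\rho\eta(t)\|\to0$ and that $e^{i\theta}z$ converges. Finally, the decomposition \eqref{dec} is Lipschitz in $\psi$, so $\de+|z(0)-z_*|\les\|\psi(0)-Q[z_*]\|$. This gives \eqref{orb}. \qed

\section{Proof of Theorem \ref{thm2}}

We now use \eqref{ric} with a small parameter $h\le h_0$. In this regime $v-\nu$ is the part of $v$ at frequencies above $1/h$. Define
$$
\Lambda G(x)=\int_0^\infty e^{-s}G(x+2hs)\,ds,\qquad\Pi=1-\Lambda,
$$
and let $\Gamma_hG(x)=|G(x)|+\int_0^\infty e^{-s/2}|G(x+2hs)|\,ds$. These operators are bounded on $L^2$ with the weights $\rho^j$, $|j|\le3$, uniformly in $h\le h_0$. We have $2h\p_x\Lambda=-\Pi$. Since $\Pi$ has the symbol $-2ihk/(1-2ihk)$,
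\begin{equation}\label{Hs}
\|G\|_{H^s}^2\simeq\|G\|^2+\int_0^{h_0}\|\Pi G\|^2\frac{dh}{h^{1+2s}}\quad(0<s<1),\qquad\|G_x\|=\sup_{h\le h_0}\frac{\|\Pi G\|}{2h}.
\end{equation}

\begin{proposition}\label{env}
If $\psi$ is an $H^1$ solution of small charge and $|\eta|\le1$ on $[0,T]\times\R$, then
$$\sup_{[0,T]}\|\Pi\eta(t)\|\les\|\Pi\eta(0)\|+h\de\qquad\text{for }0<h\le h_0.$$
\end{proposition}

\begin{proof}
Equation \eqref{ric} has the form $\nu=\Lambda(v+h\mathcal P)$, where $\mathcal P$ is a polynomial in $\eta,\nu$ and their conjugates without a constant term. We solve it by contraction in $L^2\cap L^\infty$. The solution is $C^1$ in $t$ with values in $L^2$. Put $d=v-\nu$. By \eqref{ric} and Lemma \ref{defect},
\begin{equation}\label{de}
\begin{aligned}
|\nu|&\les\Gamma_h\eta,&\qquad d&=\Pi v+O(h\Gamma_h\eta),\\
|e|&\les\Gamma_hF,&g-e&=\Pi g+O(h\Gamma_hF).
\end{aligned}
\end{equation}
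Define
$$
\mathcal J_+=|d|^2+h|\nu|^2\Im(\bar d\nu),\qquad\mathcal J_-=-h^2|\nu|^2\big(1+\Re(\bar u\nu)\big).
$$
By \eqref{uv} and \eqref{ric2}, $D_-d=h(\nu+\bar u\nu^2)+g-e$. Write $\bar d\nu=p_1+ip_2$ and $\bar u\nu=q_1+iq_2$. Substituting the equations for $D_-d$, $D_\pm\nu$ and $D_+u$, we find that the terms free of $e,f,g$ in $\p_-\mathcal J_+$ and in $\p_+\mathcal J_-$ are the same, namely
$$
h(2p_1+3p_1q_1+p_2q_2)-h^2|\nu|^2(3p_2+3q_1p_2+p_1q_2+|\nu|^2q_2).
$$
By \eqref{de}, therefore,
\begin{equation}\label{J}
\p_-\mathcal J_+-\p_+\mathcal J_-=2\Re(\overline{\Pi v}\,\Pi g)+O\big(h|\Pi v|\,\Gamma_hF+h|\Pi g|\,\Gamma_h\eta+h^2\Gamma_h\eta\,\Gamma_hF\big).
\end{equation}

Let $\Omega=\|\rho\Pi\eta\|+hy$. From $\eta=\Pi\eta+\Lambda\eta$ and $2h\p_x\Lambda=-\Pi$ we obtain
$$\|\rho(\eta(\cdot+2hs)-\eta)\|\les(1+s)e^{2\ka hs}\,\Omega\qquad(s\ge0).$$
Since $|\eta|\le1$, and $V$ and $Q$ are Lipschitz with exponential decay, it follows that
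\begin{gather*}
\|\rho^{-1}\Pi F_1\|\les\ve\Omega,\qquad\|\rho^{-1}\Pi F_2\|\les h|\mu|,\qquad\|\rho\,\Pi N(\eta)\|\les\Omega,\\
\|\rho^{-1}(\Pi V-V\Pi)\eta\|\les hy,\qquad\|\rho^{-1}F\|\les y+|\mu| .
\end{gather*}
We integrate \eqref{J} against the bounded weight $\Psi(x)=1+\int_{-\infty}^x\rho^2$. The entry $V_{22}$ is real and makes no contribution to the leading term. With $a=-2i\Psi V_{21}$ we get
$$
\frac d{dt}\int\Psi(\mathcal J_+-\mathcal J_-)+\|\rho\Pi v\|^2=\Re\int a\,\overline{\Pi v}\,\Pi u+O\big(\ve\Omega^2+h\Omega(y+|\mu|)\big).
$$

The integral on the right couples waves moving in opposite directions, and it is a time derivative up to lower order terms. Indeed, let $\mathcal B=h\int a\,\overline{\Pi v}\,\Lambda u$. By \eqref{uv} and the bounds above,
$$\|\rho\,\Pi\p_-v\|\les\Omega+h|\mu|,\qquad\|\rho\,\Lambda\p_+u\|\les y+|\mu|.$$
An integration by parts then gives
$$
\dot{\mathcal B}=-2h\int a\,\overline{\Pi v}\,\p_x\Lambda u+O\big(h\Omega(y+|\mu|)\big)=\int a\,\overline{\Pi v}\,\Pi u+O\big(h\Omega(y+|\mu|)\big).
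$$
So $\mathcal M=\int\Psi(\mathcal J_+-\mathcal J_-)-\Re\mathcal B$ satisfies
$$
\dot{\mathcal M}+\|\rho\Pi v\|^2\les\ve\Omega^2+h\Omega(y+|\mu|),\qquad\mathcal M=\int\Psi|\Pi v|^2+O\big(hK\|\Pi v\|+h^2K^2\big).
$$

The reflection $x\mapsto-x$, $u\leftrightarrow v$ gives the same relations for $u$, with the reflected operators $\Lambda^\flat$ and $\Pi^\flat$. Since $\Pi^\flat=(1-2\Lambda^\flat)\Pi$ and $\Pi=(1-2\Lambda)\Pi^\flat$, the weighted norms of $\Pi G$ and $\Pi^\flat G$ are equivalent. We add the two inequalities, absorb the multiples of $\|\rho\Pi\eta\|^2$ on the right, and integrate in time. By \eqref{final},
$$
\sup_{[0,T]}\|\Pi\eta\|^2\les\|\Pi\eta(0)\|^2+h^2\de^2+h\de\sup_{[0,T]}\|\Pi\eta\| .
$$
The proposition follows.
\end{proof}

Let $\psi$ be an $H^1$ solution whose initial $H^s$ norm is small. As long as $|\eta|\le1$, Proposition \ref{env}, \eqref{Hs} and \eqref{final} give $\|\eta(t)\|_{H^s}\les\|\eta(0)\|_{H^s}$. Since $H^s\subset L^\infty$, the condition $|\eta|\le1$ persists for all time. The bound extends to $H^s$ data by approximation. Interpolating it with $\|\rho\eta(t)\|\to0$ gives $\|\rho\eta(t)\|_{L^\infty}\to0$. The $H^s$ form of \eqref{orb} follows as in Section 8. \qed

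\section{Proof of Theorem \ref{thm3}}

By density we may assume that the ball is centered at some $\psi_*\in C_c^\infty$. Take $x_0$ to the right of the support of $\psi_*$. Let $\phi\in C_c^\infty(0,1)$ be real and not identically zero, with $\phi'\ne0$ almost everywhere on $\{\phi\ne0\}$. For $k\ge1$ put
$$
\psi(0,x)=\psi_*(x)+\big(a\,\phi(k(x-x_0)),\,0\big),\qquad a=\de k^{1/2-s}.
$$
Then $\|\psi(0)-\psi_*\|_{H^s}\le C_\phi\de$. We fix $\de$ so that these data lie in the ball for all $k$. We also fix $\tau>0$ and follow the solution up to the time $T=\tau/a^2$. Since $s<1$,
$$
T/k=\tau\de^{-2}k^{2s-2}\to0\qquad\text{as }k\to\infty .
$$

Consider the strip $0\le t\le T$, $0\le\xi\le1$, where $\xi=k(x-x_0-t)$. Let $m$ be the maximum of $|\psi_1|$ in the strip. The solution vanishes for $\xi\ge1$, and $\psi_2$ vanishes in the strip at $t=0$. A left-moving characteristic crosses the strip in time at most $1/k$. The inequalities $|\p_-|\psi_2||\les|\psi_1|$ and $|\p_+|\psi_1||\les|\psi_2|$ therefore give, in the strip,
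$$
|\psi_2|\les m/k,\qquad\big||\psi_1|-a|\phi(\xi)|\big|\les mT/k .
$$
Hence $m\le C_\phi a$ for large $k$.

We now integrate
$$
\p_+\psi_1=-i\big(V_{11}+2c_1|\psi_1|^2+c_2|\psi_2|^2\big)\psi_1+O(|\psi_2|)
$$
along the line $\xi={\rm const}$, from $0$ to $T$. The integral of $|\psi_1|^2$ is $\tau\phi(\xi)^2+o(1)$, and that of $|\psi_2|^2$ is $o(1)$. The integral of $V_{11}$ differs from its value at $\xi=0$ by $O(1/k)$. The last term contributes $o(a)$. So there are real constants $\varphi_k$ such that
$$
U_k(\xi):=a^{-1}e^{i\varphi_k}\psi_1(T,x_0+T+\xi/k)\ \longrightarrow\ U^\tau(\xi):=\phi(\xi)e^{-2ic_1\tau\phi(\xi)^2}
$$
uniformly on $[0,1]$.

Let $[U]^2=\int_0^1\int_0^1|U(\xi)-U(\xi')|^2|\xi-\xi'|^{-1-2s}d\xi\,d\xi'$. By scaling, $\|\psi(T)\|_{H^s}^2\gtrsim a^2k^{2s-1}[U_k]^2=\de^2[U_k]^2$. The Fatou lemma gives
$$
\liminf_{k\to\infty}\|\psi(T)\|_{H^s}\gtrsim\de\,[U^\tau].
$$
Since $c_1\ne0$, the functions $U^\tau$ converge weakly to zero in $L^2(0,1)$ as $\tau\to\infty$, while their norms equal $\|\phi\|$. The embedding $H^s(0,1)\subset L^2(0,1)$ is compact, so $[U^\tau]\to\infty$. Choosing $\tau$ large and then $k$ large proves the first claim.

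The orbit of a gap soliton is bounded in $H^s$, so it is unstable. If $s>\frac12$, the set of data with $\sup_{t\ge0}\|\psi(t)\|_{H^s}>M$ is open by Proposition \ref{wp}, and we have shown that it is dense. The last claim follows from the Baire theorem. \qed

\end{document}
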